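\documentclass[letterpaper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}

\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}{Corollary}
\newtheorem{question}{Question}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem*{question*}{Questions}
\newtheorem*{thm*}{Theorem}
\newtheorem*{warn}{Warning}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\lk}{\mathrm{lk}}
\newcommand{\slk}{\mathrm{sl}}

\title{Anosov flows in dimension three are determined\\ by their contact structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An oriented Anosov flow on a closed three-manifold is tangent to a negative and a positive contact structure. We prove that the isotopy classes of these two structures determine the flow up to an orbit equivalence isotopic to the identity. With the invariance theorem of Bowden and Massoni, this makes the bi-contact structure and the Liouville domain complete invariants of the flow, answering questions of Hozoori, Massoni and Bowden--Massoni. Bowden and Colin proved the case of hyperbolic manifolds by way of periodic orbits. Our proof includes toroidal manifolds and non-transitive flows: it detects closed transversals of the weak foliations by self-linking numbers, and rebuilds the orbit space from them. We also show that the positive contact structure alone decides whether the flow is positively skewed, as asked by Barthelm\'e.
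\end{abstract}

\tableofcontents

\section{Introduction}

We fix a closed, connected, oriented three-manifold $M$ and write $G=\pi_1(M)$. Anosov flows are smooth and \textbf{oriented}: the bundles $E^s$ and $E^u$ carry orientations such that $(X,E^s,E^u)$ orients $M$, where $X$ is the generator. Contact structures are cooriented, and isotopies respect coorientations. Flows need not be transitive, and $M$ may contain essential tori. Two Anosov flows are \textbf{isotopically equivalent} if a homeomorphism isotopic to the identity matches their oriented orbits and the coorientations of their weak foliations.

\medskip

Mitsumatsu~\cite{Mit} and Eliashberg--Thurston~\cite{ET} found that an Anosov flow is tangent to a \emph{bi-contact structure} $(\xi_-,\xi_+)$, a transverse pair of contact structures of opposite signs. Suitable contact forms combine into a Liouville form
$$\lambda=e^{-s}\alpha_-+e^s\alpha_+$$
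on $V=\R_s\times M$; see~\cite{Mit,Hoz,Mas}. Massoni~\cite{Mas} proved that the choices involved form a contractible space. We call $(V,\lambda)$ the \textbf{Anosov Liouville manifold} of the flow, and $[-A,A]\times M$, for large $A$, its \textbf{Anosov Liouville domain}. Although orbit equivalences are rarely smooth, they preserve these objects:

\begin{thm*}[Bowden--Massoni \cite{BoM}, Theorems C and D]
Isotopically equivalent Anosov flows have homotopic bi-contact structures and homotopic Anosov Liouville domains.
\end{thm*}

To classify flows by contact geometry, one needs the converse.

\begin{question*}\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item If two Anosov flows are homotopic through projectively Anosov flows, are they orbit equivalent? (\cite[Question 7.2]{Hoz}, \cite[Question 4]{Mas})
\item Is it enough that their contact structures are isotopic, by two unrelated isotopies? (Compare \cite[Questions 1 and 3]{Mas}.)
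\item Does the Anosov Liouville manifold determine the flow? (\cite[Question 3]{BoM})
\end{enumerate}
\end{question*}

Among skewed $\R$-covered flows, positive answers follow from~\cite{BaM,Mar,BoM}. The strongest earlier result is due to Bowden and Colin~\cite{BC}. They proved that $\xi_-$ and $\xi_+$ determine the unoriented free homotopy classes of periodic orbits. By a theorem of Barthelm\'e--Frankel--Mann~\cite{BFrM}, these classes determine the flow when $M$ is hyperbolic, and more generally when the flow is transitive and has no tree of scalloped regions. This route cannot reach the general case. There are inequivalent flows with the same periodic classes~\cite{BFeM}, and the periodic orbits of a non-transitive flow never cross the tori along which its pieces are glued.

We answer the three questions with no hypothesis on the manifold or on the dynamics.

\begin{thmintro}\label{thm:main}
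For Anosov flows $\Phi_0$ and $\Phi_1$ on $M$, the following are equivalent.
\begin{enumerate}[label=(\arabic*)]
\item The flows are isotopically equivalent.
\item Their bi-contact structures are homotopic; equivalently, the flows are homotopic through oriented projectively Anosov flows.
\item Their Anosov Liouville domains are homotopic.
\item $\xi^0_-$ is isotopic to $\xi^1_-$, and $\xi^0_+$ is isotopic to $\xi^1_+$.
\end{enumerate}
\end{thmintro}

By the theorem quoted above, (1) implies (2) and (3), and each of these implies (4) by Gray stability. Our contribution is that (4) implies (1).

\begin{warn}
Coorientations matter in Theorem~\ref{thm:main}. Reversing that of $\xi_-$ or of $\xi_+$ reverses time, so the plane fields alone determine the flow up to its direction. Also, one of the two structures is not enough in general, as the examples of~\cite{BF} show; see~\cite{BoM}.
\end{warn}

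\begin{corintro}\label{cor:symp}
There is an exact symplectomorphism $\psi:(V,\lambda_0)\to(V,\lambda_1)$ with $\psi^*\lambda_1-\lambda_0$ compactly supported if and only if there is an orbit equivalence from $\Phi_0$ to $\Phi_1$ preserving the coorientation of the weak-stable foliation.
\end{corintro}

\begin{proof}
For a diffeomorphism $f$ of $M$, orient $f_*\Phi$ by pushing forward the orientation of $E^u$. The map $(s,x)\mapsto(s\deg f,f(x))$ identifies the Anosov Liouville manifolds of $\Phi$ and $f_*\Phi$. Any homeomorphism of $M$ is isotopic to a diffeomorphism, so one direction follows from Theorem~\ref{thm:main} and~\cite[Proposition 11.8]{CE}.

Conversely, $\psi$ conjugates the Liouville flows near infinity, so it induces a contactomorphism of ideal boundaries. Its two components are diffeomorphisms of $M$, both homotopic to the composition $M\simeq V\to V\simeq M$. Let $f$ be one of them and replace $\Phi_0$ by $f_*\Phi_0$. Both components become homotopic, hence isotopic, to the identity (see (F2) below), and condition (4) holds.
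\end{proof}

\begin{corintro}
A mapping class of $M$ contains a self orbit equivalence of $\Phi$ preserving all orientations if and only if it fixes the isotopy classes of $\xi_-$ and $\xi_+$. Two transitive Anosov flows satisfying (4) are homotopic through Anosov flows.
\end{corintro}

\begin{proof}
For the first statement, apply Theorem~\ref{thm:main} to $\Phi$ and $f_*\Phi$. For the second, Gu and Shi~\cite{GS} proved that isotopically equivalent transitive Anosov flows are joined by a path of Anosov flows.
\end{proof}

Our proof uses the closed transversals of the weak foliations. Draw the orbit space with its stable leaves horizontal and its unstable leaves vertical. For $g\in G$, join a point to its image under $g^n$ by a path made of leaf segments, with as few \emph{southward} segments as possible. Let $\ell(g)$ be the linear growth rate of this number, and call $g$ \textbf{loxodromic} if $\ell(g)+\ell(g^{-1})>0$.

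On the contact side, consider knots $K_\pm$ in the open solid torus $\widetilde M/\langle g\rangle$ which are isotopic to the oriented core and positively transverse to $\xi_\pm$. The vector field $X$ frames both. Let $\slk(g)$ be the supremum of the framing of $K_+$ minus the framing of $K_-$.

\begin{thmintro}\label{thm:formula}
If $g$ is loxodromic, then
$$\lim_{n\to\infty}\frac{\slk(g^n)}{n}=-2\,\ell(g).$$
This limit vanishes exactly when $g$ is freely homotopic to a positive closed transversal of the weak-stable foliation.
\end{thmintro}

Bowden and Colin~\cite{BC} already use these solid tori, and the embedding of $\widetilde M$ in the space of contact elements of the orbit space. They suggest studying the difference of the asymptotic slopes of $\xi_-$ and $\xi_+$ as a function on $G$. Theorem~\ref{thm:formula} computes a related quantity, which distinguishes $g$ from $g^{-1}$. This asymmetry lets us recover the partial order on each leaf space, and then the orbit space itself.

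The same estimates answer a question of Barthelm\'e~\cite{B25}, which is also~\cite[Question 5]{BoM}.

\begin{thmintro}\label{thm:skew}
If $\Phi_0$ is positively skewed and $\xi^1_+$ is isotopic to $\xi^0_+$, then $\Phi_1$ is positively skewed.
\end{thmintro}

We do not treat the finiteness problem for Anosov flows, which was solved on hyperbolic manifolds in~\cite{BC,GL}. Our arguments are three-dimensional, and they leave open the following

\begin{question}
Does Corollary~\ref{cor:symp} hold for symplectomorphisms with no condition at infinity?
\end{question}

\section{Rectilinear paths in the orbit space}

\subsection{Preliminary definitions}

Let $\Phi$ be an Anosov flow. We fix a defining pair as in~\cite[Section 3.1]{Mas}. It consists of $\mathcal C^1$ forms with $\ker\alpha_u=E^{ws}$, $\ker\alpha_s=E^{wu}$ and
$$\mathcal L_X\alpha_s=r_s\alpha_s,\qquad \mathcal L_X\alpha_u=r_u\alpha_u,\qquad r_s<0<r_u.$$
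The contact forms $\alpha_\pm$ are smooth $\mathcal C^1$-approximations of $\alpha_u\mp\alpha_s$ which vanish on $X$.

The \textbf{orbit space} $\cO$ of the lifted flow is a smooth plane with a $G$-action, and $\widetilde M\to\cO$ is a principal $\R$-bundle~\cite{Bar,Fen94}. The weak foliations descend to transverse $\mathcal C^1$ foliations by smooth proper lines. Two distinct leaves meet at most once. Stable leaves are called \textbf{horizontal} and unstable leaves \textbf{vertical}. North means $\alpha_u>0$ and east means $\alpha_s>0$.

A \textbf{rectilinear path} is a finite concatenation of leaf segments. It is a northeast \textbf{staircase} if all its segments head north or east, and similarly for the other three diagonal directions. The northeast \textbf{quadrant} of a point is the open set lying north of its horizontal leaf and east of its vertical leaf.

The space $\Lambda$ of horizontal leaves is a simply connected oriented $1$-manifold, possibly non-Hausdorff. A leaf $x\in\Lambda$ cuts $\cO$ into a northern side $x^+$ and a southern side $x^-$. We write $x\le y$ if some rectilinear path from $x$ to $y$ has no southward segment. This is a partial order. If $x<y$, then $\overline{y^+}\subset x^+$, and $[x,y]$ is a compact arc in $\Lambda$ whose interior leaves separate $x$ from $y$.

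Two horizontal leaves are \textbf{adjacent} if a vertical leaf meets both. A leaf $z\in\Lambda$ is an \textbf{upper fork} if there is a \emph{partner} $z'\neq z$ such that the leaves just below $z$ are also the leaves just below $z'$. In that case $z^+$ and $z'^+$ are disjoint. \textbf{Lower forks} are defined symmetrically.

We use the following classical facts; see also~\cite{Book}.
\begin{enumerate}[label=(F\arabic*)]
\item Exactly one of three cases occurs~\cite{Bar,Fen94}.
\begin{itemize}
\item $\Phi$ is a \textbf{suspension}, i.e., it is orbit equivalent to the suspension of a linear map of $T^2$. This happens if and only if $G$ is solvable~\cite{Pl}.
\item $\Phi$ is \textbf{skewed}. Then $\Lambda=\R$, and $G$ acts minimally on it, commuting with $x\mapsto x+1$. Moreover $\cO=\{(v,x):0<x-v<1\}$ with the diagonal action. The flow is \textbf{positively} skewed if $v$ increases eastward, and negatively skewed otherwise.
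\item $\Phi$ is \textbf{branching}, i.e., both leaf spaces are non-Hausdorff.
\end{itemize}
\item A $G$-equivariant homeomorphism $\cO_0\to\cO_1$ which respects the horizontal and the vertical foliations is induced by an orbit equivalence homotopic to the identity~\cite[Th\'eor\`eme 3.4]{Bar}. Since $M$ is irreducible with infinite fundamental group, homotopic homeomorphisms of $M$ are isotopic, by geometrization and~\cite{Wa,Sc,BO,GMT}.
\end{enumerate}

The next lemma is proved in Appendix~\ref{app}.

\begin{lem}\label{lem:forks}
If $\Phi$ is branching, then upper forks are dense in $\Lambda$, and so are lower forks.
\end{lem}

\subsection{Staircases}

The Reeb fields of $\alpha_-$ and $\alpha_+$ point strictly northeast and strictly northwest, respectively~\cite{Hoz}, \cite[Section 3.2]{Mas}. They preserve volume, and this replaces the transitivity of $\Phi$ in our arguments. For $p\in\cO$, let $P_p$ be the semigroup of all $g\in G$ such that a northwest staircase runs from $p$ to $gp$.

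\begin{lem}\label{lem:stairs}\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item For all $p,q\in\cO$ and each diagonal direction, a staircase in that direction joins $p$ to a point of $Gq$.
\item A non-zero homomorphism $\varphi:G\to\R$ takes both signs on $P_p$.
\end{enumerate}
\end{lem}

\begin{proof}
Call a piecewise smooth path in $M$ \emph{admissible} if $\alpha_s<0<\alpha_u$ along it. Its lift projects to a path in $\cO$ which can be replaced by a northwest staircase with the same endpoints.

Let $U$ be the open set of points reached from a given point by admissible paths. The time-one map $\rho$ of the Reeb flow of $\alpha_+$ sends $\overline U$ into $U$, since admissibility is an open condition. As $\rho$ preserves volume, the open set $U\setminus\rho(\overline U)$ has volume zero and is empty. So $U=\rho(\overline U)$ is closed, and $U=M$. The other three directions are treated with $\alpha_-$ and with the reversed Reeb flows. This proves (1).

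For (2), represent $\varphi$ by a closed form $\beta$, and choose a closed $2$-form $\eta$ with $\int\beta\wedge\eta\ne0$. Put $\mu=\alpha_+\wedge d\alpha_+$ and define $R$ by $\iota_R\mu=d\alpha_++\epsilon\eta$. For small $\epsilon$ of either sign, $R$ preserves $\mu$, has admissible orbits, and satisfies $\int\beta(R)\mu=\epsilon\int\beta\wedge\eta$. Hence the integral of $\beta$ over admissible paths is unbounded above and below. By (1) and compactness, such paths extend to admissible loops at a fixed base point, with a bounded change in the integral.
\end{proof}

\begin{lem}\label{lem:quad}
Let $\Phi$ be branching and $p\in\cO$. In each diagonal direction, a staircase joins $p$ to a horizontal leaf contained in the corresponding quadrant of $p$.
\end{lem}

\begin{proof}
Take an upper fork $z$ with partner $z'$. On a leaf just below them, choose points $q,q'$ from which northward segments reach $z,z'$. We may assume that $q$ is west of $q'$. No vertical leaf meets both $z$ and $z'$. So $z'$ lies in the northeast quadrant of $q$, and is reached from $q$ by heading east and then north. By Lemma~\ref{lem:stairs}, a northeast staircase joins $p$ to some $gq$, and the northeast quadrant of $gq$ is contained in that of $p$. For the northwest direction use $q'$ and $z$. For the southern directions use a lower fork.
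\end{proof}

\subsection{The southward distance}

\begin{defn}
For $x,y\in\Lambda$, let $d(x,y)$ be the least number of southward segments in a rectilinear path from $x$ to $y$. For $g\in G$, set
$$\ell(g)=\lim_{n\to\infty}\frac{d(x,g^nx)}{n},\qquad \delta(g)=\ell(g^{-1})-\ell(g).$$
We call $g$ \textbf{loxodromic} if $\ell(g)+\ell(g^{-1})>0$, and \textbf{ascending} if in addition $x<gx$ for some $x\in\Lambda$.
\end{defn}

The function $d$ is $G$-invariant and satisfies the triangle inequality. Thus the limit exists, does not depend on $x$, and $d(x,g^nx)\geq n\ell(g)$. If $z$ separates $x$ from $y$, then $d(x,y)$ is at least $d(x,z)$ and at least $d(z,y)$.

Let $\Gamma$ be the graph whose vertices are the leaves of both foliations, with an edge between leaves that cross. It is quasi-isometric to a tree by~\cite[Theorem 2.4]{BMPZ}. Its metric satisfies $\mathrm{dist}(x,y)\ge d(x,y)+d(y,x)$.

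\begin{lem}\label{lem:basic}\leavevmode
\begin{enumerate}[label=(\arabic*)]
\item If $g\overline{x^+}\subset x^+$, then $\ell(g)=d(x,gx)$.
\item If $g\overline{x^-}\subset x^-$ and $x,gx$ are not adjacent, then $\ell(g)\ge1$. In particular, $h$ is ascending if $x<hx$ and these two leaves are not adjacent.
\item $\delta$ is a homogeneous quasimorphism.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A path from $x$ to $g^nx$ first reaches each $g^jx$, $0<j<n$, while heading north. Cutting it at these points splits no southward segment. Hence $d(x,g^nx)=n\,d(x,gx)$.

(2) A path from $x$ to $g^nx$ crosses each intermediate $g^jx$ southward, and no segment crosses two of them. For the last statement take $g=h^{-1}$.

(3) Since $\Gamma$ is a quasi-tree, for any $x_1,x_2,x_3\in\Lambda$ there is $m\in\Lambda$ within uniformly bounded distance of every path joining two of them. So $d(x_i,x_j)=d(x_i,m)+d(m,x_j)+O(1)$ for $i\neq j$. It follows that $g\mapsto d(gx,x)-d(x,gx)$ is a quasimorphism, and $\delta$ is its homogenization.
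\end{proof}

\begin{lem}\label{lem:exist}
If $\Phi$ is not a suspension, there are $p\in\cO$ and an ascending $h$ such that $gh$ is ascending for every $g\in P_p$. If moreover $\Phi$ is not positively skewed, we can take $h\in P_p$.
\end{lem}

\begin{proof}
We first find a staircase from a point $p$, on a horizontal leaf $x$, to a leaf $y>x$ not adjacent to $x$. In the skewed case take $y=x+1$. The staircase heads northeast or northwest according as the flow is positively or negatively skewed. In the branching case, apply Lemma~\ref{lem:quad} at any point $q$ in the southeast and northwest directions. This gives a northwest staircase between two horizontal leaves separated by the vertical leaf of $q$.

By Lemma~\ref{lem:stairs}, the staircase can be continued to a point $hp$. For $g\in P_p$ we have $x\le gx<ghx$, and the last two leaves are not adjacent. So neither are $x$ and $ghx$, and Lemma~\ref{lem:basic}(2) applies.
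\end{proof}

The distance $d$ is witnessed by a sequence of separating leaves.

\begin{lem}\label{lem:chain}
For distinct $x,y\in\Lambda$, there are disjoint leaves $x=c_0,c_1,\dots,c_{r+1}=y$ with the following properties.
\begin{enumerate}[label=(\arabic*)]
\item The leaves $c_0,\dots,c_r$ are alternately horizontal and vertical, and $c_j$ separates $c_i$ from $c_k$ whenever $i<j<k$.
\item Consecutive leaves are joined, in the strip between them, by a rectilinear arc with at most one corner which is transverse to both.
\item At least $d(x,y)-1$ of the leaves $c_0,\dots,c_r$ are horizontal with $y$ on their southern side.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $c_i$ is constructed and is disjoint from $y$. Let $S_i$ be the union of the leaves crossing $c_i$. It is open and connected, and its complement is a disjoint union of closed half-planes bounded by leaves of the type opposite to $c_i$. If $y$ meets $S_i$ or is one of these boundary leaves, we stop and set $r=i$. Otherwise, let $c_{i+1}$ bound the half-plane containing $y$.

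The process ends. Indeed, let $c_i=l_0,l_1,\dots,l_n=y$ be a geodesic in $\Gamma$. Then $l_1\subset S_i$, so $c_{i+1}$ meets some $l_j$ with $j\geq2$. Hence $\mathrm{dist}(c_{i+1},y)<n$. Property (1) holds by construction.

If $c_{i+1}\subset\partial S_i$, move a short way from $c_{i+1}$ into $S_i$ along a crossing leaf, then follow the leaf which crosses $c_i$. If $y$ meets $S_r$, a single segment joins it to $c_r$. This gives (2).

For (3), choose $p_r\in S_r$ on $y$, or joined to $y$ by a short segment. Suppose that $p_i\in S_i$ lies on the same side of $c_i$ as $y$. Follow the leaf through $p_i$ that crosses $c_i$, and stop just beyond $c_i$ at a point $p_{i-1}\in S_{i-1}$; when $i=0$, stop on $c_0$. Read backward, this is a path from $x$ to $y$. It has one segment for each $c_i$ with $i\le r$, which passes $c_i$ toward the side of $y$, and at most one more segment.
\end{proof}

\begin{lem}\label{lem:axis}
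Let $g$ be loxodromic. Then $\cO/\langle g\rangle$ is an open annulus, and:
\begin{enumerate}[label=(\arabic*)]
\item Some side $H$ of some horizontal leaf $z$ satisfies $g^n\overline H\subset H$ for all large $n$.
\item For any such $H$, each leaf lies in $g^{-n}H\setminus g^n\overline H$ for all large $n$.
\item $g$ is ascending if and only if $\ell(g)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The distance $\mathrm{dist}(x,g^nx)$ grows linearly, and the leaves meeting a compact set form a bounded subset of $\Gamma$. So $\langle g\rangle$ acts freely and properly on $\cO$. It preserves orientation, hence the quotient is an annulus.

(1) Let $\gamma$ be a path from a point $p$ to $gp$. There is $C\geq 1$ such that $|i-j|\le C$ whenever $g^i\gamma$ and $g^j\gamma$ meet leaves at distance at most $6$. Take $N>2C$, and apply Lemma~\ref{lem:chain} to the horizontal leaves of $g^{-N}p$ and $g^Np$. Each $c_i$ meets some $g^j\gamma$, and successive horizontal leaves of the sequence are at distance at most $6$. So one of them, $z$, meets $g^j\gamma$ for some $|j|\le C$. It misses $g^j\gamma$ for $|j|>2C$, and it separates $g^{-N}p$ from $g^Np$. Let $H$ be its side containing $g^j\gamma$ for $j>2C$. For $n>3C$, the leaf $g^nz$ lies in $H$ and $g^{-n}z$ lies outside $\overline H$. Therefore $g^n\overline H\subset H$.

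(2) Join the given leaf to $z$ by a path in $\Gamma$. For large $n$, no leaf of this path meets $g^{\pm n}z$.

(3) If $x<gx$, then $\ell(g)=0$. Conversely, suppose $\ell(g)=0$. Lemma~\ref{lem:basic}(2), applied to a large power, shows that $H=z^+$. By Lemma~\ref{lem:basic}(1), $z<g^nz$ for all large $n$. Then $z$ and $gz$ both lie in the arc $[g^{-n}z,g^{n+1}z]$, so they are comparable, and necessarily $z<gz$.
\end{proof}

\section{From rectilinear paths to transverse knots and back}

In this section we prove Theorem~\ref{thm:formula}.

\subsection{Self-linking in cyclic covers}

Since $\alpha_\pm(X)=0$, the value of $\alpha_\pm$ at a point of $\widetilde M$ comes from a covector on $\cO$. This defines equivariant maps $j_\pm$ from $\widetilde M$ to the bundle $S^*\cO$ of cotangent rays, which pull the tautological contact structure back to $\xi_\pm$. Along an orbit, the ray turns with non-zero speed by the contact condition. It tends to the rays of $\alpha_u$ and $\mp\alpha_s$ at the two ends, because $r_s<0<r_u$. So $j_\pm$ is a contactomorphism onto the open set
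\begin{equation}\label{eq:Q}
Q_\pm=\big\{[a\,\alpha_u\mp b\,\alpha_s]:a,b>0\big\}\subset S^*\cO.
\end{equation}

Let $g$ be loxodromic. Then $M_g=\widetilde M/\langle g\rangle$ is an $\R$-bundle over the annulus $A_g=\cO/\langle g\rangle$. A \textbf{core} is an oriented knot in $M_g$ which represents $g$ and is isotopic to a lift of a simple loop in $A_g$. Equivalently, it represents $g$ and its complement has fundamental group $\Z^2$, since its exterior in a large solid torus is then $T^2\times[0,1]$. In particular, this notion does not depend on the flow.

Embedding $A_g$ in the plane, we embed $M_g\cong A_g\times\R$ in $\R^3$, preserving orientation. This defines a linking number $\lk$, computed as usual from crossings in $A_g$. If $K$ is nowhere tangent to $X$, let $w(K)$ be the linking number of $K$ with its push-off along $X$. It is the writhe of the projection of $K$.

\begin{defn}
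With $K_\pm$ ranging over the cores positively transverse to $\xi_\pm$, we set
$$\slk_+(g)=\sup w(K_+),\qquad \slk_-(g)=\sup\big(-w(K_-)\big),\qquad \slk=\slk_++\slk_-.$$
\end{defn}

These numbers depend on the flow through $\lk$ and through the framing $X$. Both dependences are easy to describe.

\begin{lem}\label{lem:compare}
Let $\Phi_0,\Phi_1$ be Anosov flows. There are integers $c(g)=c(g^{-1})$, defined when $g$ is loxodromic for both, with the following property. For either sign, if $\xi^0_\pm$ is isotopic to $\xi^1_\pm$, then there is a homomorphism $\varphi_\pm:G\to\Z$ such that, for all these $g$,
$$\slk^1_\pm(g)=\slk^0_\pm(g)+\varphi_\pm(g)\pm c(g).$$
\end{lem}

\begin{proof}
The difference $\lk_1-\lk_0$ on two-component links in $M_g$ is unchanged by crossing changes. So it depends only on the homotopy classes of the components. Let $c(g)$ be its value when both represent $g$. Reversing both components gives $c(g)=c(g^{-1})$.

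Let $f$ be a contactomorphism from $\xi^0_\pm$ to $\xi^1_\pm$, isotopic to the identity. The relative winding of the sections $f^*X_1$ and $X_0$ of $\xi^0_\pm$ is a homomorphism $\omega:G\to\Z$. Lift the isotopy to $M_g$. Then $f$ gives a bijection between the positively transverse cores of the two structures, and it preserves $\lk_0$. Thus $w_1(fK)=w_0(K)+\omega(g)+c(g)$, and we take $\varphi_\pm=\pm\omega$.
\end{proof}

\subsection{From rectilinear paths to transverse knots}

\begin{prop}\label{prop:lower}
Let $g$ be loxodromic. Suppose that a rectilinear path from $p$ to $gp$ has $n_S$ southward, $n_E$ eastward and $n_W$ westward segments. Then
$$\slk(g)\ge-2n_S,\qquad \slk_+(g)\ge-2\min(n_S,n_E),\qquad \slk_-(g)\ge-2\min(n_S,n_W).$$
\end{prop}

\begin{proof}
Project the path to a loop in $A_g$, merge consecutive segments on the same leaf, and put the loop in general position. At a double point it splits into two rectilinear loops. Neither has more segments in any direction than the original, and one of them has positive degree in $A_g$. Repeating this, we may assume that the loop is simple; its degree is then one.

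By~\eqref{eq:Q}, a vector is positive on some covector of $Q_+$ exactly when it lies outside the closed southeast quadrant. Tilt the eastward segments slightly to the north and the southward segments slightly to the west. At each corner between an eastward and a southward segment, turn the long way round, through north and west, in a small loop with one crossing. Round the other corners in the usual way.

At each point of the new curve, the covectors of $Q_+$ which are positive on the velocity form a non-empty open interval. So the curve lifts to a knot $K_+$ positively transverse to $\xi_+$. It is a core, as the small loops can be undone by Reidemeister moves. Moreover, $|w(K_+)|$ is at most the number of corners between eastward and southward segments.

The same construction for $\xi_-$, with east and west exchanged, bounds $|w(K_-)|$ by the number of corners between westward and southward segments. Since each segment has two corners, the three inequalities follow.
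\end{proof}

\subsection{From transverse knots to rectilinear paths}

We first prove the opposite inequality in a model. For $\kappa\in\Z$, let $Y$ be the quotient of $\R^3$ by $(s,t,\theta)\mapsto(s+1,t,\theta+2\pi\kappa)$, with the contact form
$$\cos\theta\,ds+\sin\theta\,dt$$
and the orientation it defines. It is tight by Bennequin's theorem~\cite{Ben}. It is also an $\R$-bundle over the annulus $\R/\Z\times\R$. So cores, $\lk$ and $w$ are defined as before, with $\partial_\theta$ in place of $X$. Cores go once around in the direction of increasing $s$.

We use Eliashberg's inequality~\cite{El92}: in a tight contact manifold, a positively transverse link bounding an embedded oriented surface $\Sigma$ has self-linking number at most $-\chi(\Sigma)$.

\begin{lem}\label{lem:window}
Let $s_0<\dots<s_{r+1}=s_0+1$, and let $k_0,\dots,k_{r+1}=k_0+\kappa$ be integers with $|k_{i+1}-k_i|\le1$. Let $K$ be a positively transverse core of $Y$. Suppose that its preimage in $\R^3$ meets each plane $\{s=s_i\}$ only where $|\theta-2\pi k_i|<\pi$. Then
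$$w(K)\le-\nu,\qquad\text{where }\ \nu=\sum_{i=0}^r|k_{i+1}-k_i|.$$
\end{lem}

\begin{proof}
Choose $T$ with $|t|<T$ on $K$. Choose a small $\epsilon>0$ such that the hypothesis at $s_i$ persists for $|s-s_i|\le\epsilon$. We build a second positively transverse knot $L$, going around in the direction of \emph{decreasing} $s$, from two kinds of pieces.
\begin{itemize}
\item A graph $t=t(s)$ at a constant level $\theta\in\pi+2\pi\Z$. The contact form is $-ds$ there, so any such graph is positively transverse.
\item A \emph{curl}: a small loop inserted in one of the lines $t=\pm(T+1)$, with $\theta$ equal to the direction of motion. It is positively transverse and has one crossing. It changes the level by $2\pi$ or by $-2\pi$, as we choose.
\end{itemize}
Apart from curls, $L$ stays on the two lines $t=\pm(T+1)$, except for \emph{traversals} from one line to the other inside a region $|s-s_i|\le\epsilon$. A traversal is \emph{low} if it is at level $(2k_i-1)\pi$, and \emph{high} if it is at level $(2k_i+1)\pi$.

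We compute $\lk(K,L)$ from the crossings where $L$ has the larger value of $\theta$. By hypothesis, a low traversal contributes $0$. A high traversal passes over every strand of $K$ it meets, so it contributes $\pm1$. The sign depends on which line it starts from.

We describe $L$ from left to right. At $s=s_i$ it passes through $t=T+1$ at level $(2k_i-1)\pi$. Between $s_i$ and $s_{i+1}$ it does the following.
\begin{itemize}
\item If $k_{i+1}=k_i$, it runs straight.
\item If $k_{i+1}=k_i+1$, then near $s_i$ it makes a low traversal if needed, curls up, and makes a high traversal contributing $+1$. Its level is now $(2k_{i+1}-1)\pi$. Near $s_{i+1}$ it returns to $t=T+1$ by a low traversal if needed.
\item If $k_{i+1}=k_i-1$, then near $s_i$ it makes a low traversal if needed. Its level equals $(2k_{i+1}+1)\pi$. Near $s_{i+1}$ it makes a high traversal contributing $+1$, curls down, and returns to $t=T+1$ by a low traversal if needed.
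\end{itemize}
The curve closes up in $Y$. It has $\nu$ high traversals and $\nu$ curls, so $\lk(K,L)=\nu$ and $w(L)\ge-\nu$.

After undoing the curls, $L$ is a graph over the $s$-circle. We can push the high traversals up and the low ones down, as far as we like, without meeting $K$. So $L$ is isotopic in $Y\setminus K$ to a longitude of a large standard solid torus containing $K$. Since $K$ is a core, $K\cup L$ bounds an embedded oriented annulus. As $\partial_\theta$ trivializes the contact structure, Eliashberg's inequality reads
$$w(K)+w(L)+2\,\lk(K,L)\le0.$$
Hence $w(K)\le-\nu$.
\end{proof}

\begin{prop}\label{prop:upper}
Let $g$ be loxodromic and let $z$ be as in Lemma~\ref{lem:axis}. For all large $n$,
$$\slk_\pm(g^n)\le0\qquad\text{and}\qquad\slk(g^n)\le-2\,d(z,g^nz)+6.$$
\end{prop}

\begin{proof}
\textit{Step 1: coordinates.} Let $c_0,\dots,c_{r+1}$ be the leaves given by Lemma~\ref{lem:chain} for $z$ and $g^nz$. They are disjoint smooth proper lines, and they cut a fundamental domain of $g^n$ into strips. So there are coordinates $(s,t):\cO\to\R^2$ in which $g^n$ is the unit translation in $s$ and $c_i=\{s=s_i\}$.

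Let $Q\subset S^*\cO$ consist of the covectors positive on the northward vertical direction. Each fiber of $Q$ is an open half-circle, which the ray of $\alpha_u$ divides into the fibers of $Q_+$ and $Q_-$. Choose a continuous angle function $\theta$ on $Q$. The element $g^n$ changes it by a constant $2\pi\kappa$. So $j_+$ and $j_-$ give two fiberwise contact embeddings of $M_{g^n}$ in $Y$. The first preserves orientation and the second reverses it. Thus $j_\pm$ sends a transverse core $K_\pm$ to a transverse core of writhe $\pm w(K_\pm)$.

\textit{Step 2: the integers $k_i^\pm$.} Along $c_i$, the covectors $\pm ds$ vanish on a leaf, so they do not belong to $Q_+$ or $Q_-$. By connectedness, there are integers $k^\pm_i$ such that $|\theta-2\pi k_i^\pm|<\pi$ on the part of $Q_\pm$ over $c_i$. They have two properties.
\begin{enumerate}[label=(\alph*)]
\item If $c_i$ is vertical, then all of $Q$ avoids $\pm ds$ over $c_i$. So $k_i^+=k_i^-$.
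\item If $c_i$ is horizontal and $s$ increases southward across it, then the ray of $\alpha_u$ is $-ds$. Its angle is an odd multiple of $\pi$, so $k_i^+\ne k_i^-$.
\end{enumerate}

\textit{Step 3: $|k^\pm_{i+1}-k^\pm_i|\le1$.} Take the arc from $c_i$ to $c_{i+1}$ in Lemma~\ref{lem:chain}(2), and round its corner in a product chart. It is isotopic to a straight segment through embedded arcs of the strip which are transverse to the boundary. So its tangent has a continuous angle $\psi$ lying in $(-\pi/2,\pi/2)$ at both ends.

Choose a section of $Q_\pm$ along the arc, constant in the chart near the corner, with angle $\theta$. It vanishes on the tangent at most once, since it vanishes on no horizontal or vertical vector. Hence $\theta-\psi$ stays in an interval $(a,a+2\pi)$ with $a\in\pi/2+\pi\Z$. At both ends, $\theta$ then lies in $(a-\pi/2,a+5\pi/2)$. This interval contains only one odd multiple of $\pi$, which proves the claim.

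\textit{Step 4: counting.} Lemma~\ref{lem:window} now gives $\slk_\pm(g^n)\le-\nu_\pm$, where $\nu_\pm=\sum_i|k_{i+1}^\pm-k_i^\pm|$. By Lemma~\ref{lem:chain}(3), at least $d(z,g^nz)-3$ leaves $c_i$ with $0<i<r$ are as in (b). Both neighbors of such a leaf are as in (a). So the steps from $i-1$ to $i$ and from $i$ to $i+1$ each contribute at least $1$ to $\nu_++\nu_-$. Therefore $\nu_++\nu_-\ge2\,d(z,g^nz)-6$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
A path from $z$ to $g^nz$ can be extended along $g^nz$ until it ends at the image of its starting point. So Propositions~\ref{prop:lower} and~\ref{prop:upper} give
$$0\le\slk(g^n)+2\,d(z,g^nz)\le6$$
for large $n$, and the formula follows. The class $g$ contains a positive closed transversal if and only if $x<gx$ for some $x\in\Lambda$. The last statement is therefore Lemma~\ref{lem:axis}(3).
\end{proof}

\section{From contact structures to orbit equivalences}

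We now assume condition (4) of Theorem~\ref{thm:main} and prove (1). By (F1), either both flows are suspensions or neither is. Until the last step, we assume that neither is.

\subsection{Ascending elements}

\begin{prop}\label{prop:same}
The two flows have the same ascending elements, and $\delta_0=\delta_1$ on them.
\end{prop}

\begin{proof}
Put $\varphi=\varphi_++\varphi_-$. In Lemma~\ref{lem:compare}, the terms $\pm c(g)$ cancel in the sum. So Theorem~\ref{thm:formula} gives
\begin{equation}\label{eq:ell}
\ell_1(u)=\ell_0(u)-\tfrac12\varphi(u)
\end{equation}
whenever $u$ is loxodromic for both flows.

Let $g$ be ascending for $\Phi_0$, so that $\delta_0(g)>0$. Suppose that $g$ is not loxodromic for $\Phi_1$; then $\delta_1(g)=0$. By Lemma~\ref{lem:exist}, we can choose $f$ with $\delta_1(f)$ larger than the defect of $\delta_1$. The elements $u_j=g^jf$ satisfy $\delta_1(u_j)>0$ and $\delta_0(u_j)=j\delta_0(g)+O(1)$. For large $j$ they are loxodromic for both flows, and~\eqref{eq:ell} gives
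$$\ell_0(u_j)+\ell_0(u_j^{-1})=\ell_1(u_j)+\ell_1(u_j^{-1}).$$
The left side is at least $\delta_0(u_j)$, which grows linearly. The right side is at most $d_1(x,g^jx)+d_1(g^jx,x)+O(1)=o(j)$. This contradiction shows that $g$ is loxodromic for $\Phi_1$.

Now~\eqref{eq:ell} gives $\varphi(g)=-2\ell_1(g)\le0$ for every $g$ ascending for $\Phi_0$. Take $p$ and $h$ from Lemma~\ref{lem:exist} for $\Phi_0$. For $k\in P_p$ we get $\varphi(k^nh)\le0$ for all $n\geq1$, so $\varphi(k)\le0$. By Lemma~\ref{lem:stairs}(2), $\varphi=0$.

Hence $\ell_1(g^{\pm1})=\ell_0(g^{\pm1})$, and $g$ is ascending for $\Phi_1$ by Lemma~\ref{lem:axis}(3). The converse follows by symmetry.
\end{proof}

\subsection{Reconstruction of the leaf space}

Consider one flow, and let $g$ be ascending, with $x<gx$. Set
$$\cU(g)=\{z\in\Lambda: g^{-n}x<z\text{ for some }n\},\qquad \cD(g)=\{z\in\Lambda: z<g^nx\text{ for some }n\}.$$
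These sets are open and connected. They do not depend on $x$. Indeed, if $x'<gx'$, then $x$ separates $g^{-n}x'$ from $g^nx'$ for large $n$ by Lemma~\ref{lem:axis}(2), so $g^{-n}x'<x<g^nx'$.

For ascending $g$ and $h$, we write $g\prec h$ if $\cU(g)$ meets $\cD(h)$. This relation can be read from the set of ascending elements alone.

\begin{lem}\label{lem:relation}
We have $g\prec h$ if and only if there is $k\in G$ such that $h^nkg^n$ is ascending for infinitely many $n>0$.
\end{lem}

\begin{proof}
Suppose that $g\prec h$. We can choose $x<y$ with $x<gx$ and $y<hy$. By Lemma~\ref{lem:stairs}, there is $k$ with $y\le kx$. Then $f=h^nkg^n$ satisfies
$$g^{-n}x<x<h^nkx=f(g^{-n}x).$$
For large $n$ the first two leaves are not adjacent, so $f$ is ascending by Lemma~\ref{lem:basic}(2).

For the converse, fix any $x<gx$ and $y<hy$. We claim that for large $a$,
\begin{equation}\label{eq:nest}
h^a\overline{y^+}\subset g^{-a}x^+.
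\end{equation}
By Lemma~\ref{lem:axis}(2), the half-planes $h^a\overline{y^+}$ and $g^{-a}\overline{x^-}$ both avoid a fixed leaf $o\in\Lambda$ when $a$ is large. So they are disjoint or nested. If the first is contained in the second, then $d(o,g^{-a}x)\le d(o,h^ay)\le d(o,y)$. If the second is contained in the first, then $d(h^ay,o)\le d(g^{-a}x,o)\le d(x,o)$. Both fail for large $a$, because $\ell(g^{-1})$ and $\ell(h^{-1})$ are positive. This proves~\eqref{eq:nest}.

The same claim for the pair $(h,kgk^{-1})$ gives $b$ with $kg^b\overline{x^+}\subset h^{-b}y^+$. Put $x_0=g^{-a}x$ and $y_0=h^ay$. For $n\ge a+b$, the element $f=h^nkg^n$ satisfies
$$f\overline{x_0^+}\subset y_0^+,\qquad \overline{y_0^+}\subset x_0^+.$$
By Lemma~\ref{lem:basic}(1), $\ell(f)=d(x_0,fx_0)\ge d(x_0,y_0)$. If $f$ is ascending, then $x_0\le y_0$, and so $g\prec h$.
\end{proof}

\begin{prop}\label{prop:leaf}
If $\Phi_0$ is branching, then so is $\Phi_1$, and there is a $G$-equivariant orientation-preserving homeomorphism $\Lambda_0\to\Lambda_1$.
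\end{prop}

\begin{proof}
By Proposition~\ref{prop:same} and Lemma~\ref{lem:relation}, the relation $\prec$ is the same for both flows. Fix $g_0\prec h_0$, and set $L_i=\cU_i(g_0)\cap\cD_i(h_0)$. This is an increasing union of open arcs, hence an ordered line, open in $\Lambda_i$. We compactify it by $\pm\infty$.

For $g\prec h_0$ and $g_0\prec h$, the sets $\cU_i(g)$ and $\cD_i(h)$ meet $L_i$ in non-empty rays:
$$\cU_i(g)\cap L_i=\big(a_i(g),+\infty\big),\qquad \cD_i(h)\cap L_i=\big(-\infty,b_i(h)\big).$$
We claim that
\begin{equation}\label{eq:cut}
g\prec h\iff a_i(g)<b_i(h).
\end{equation}
If $a_i(g)<b_i(h)$, the rays overlap. Otherwise, take $z\in L_i$ with $b_i(h)\le z\le a_i(g)$. The connected sets $\cU_i(g)$ and $\cD_i(h)$ avoid $z$ and lie on opposite sides of it, so they are disjoint.

Suppose that $\Phi_i$ is branching, and let $z\in L_i$ be an upper fork with partner $z'$. By Lemma~\ref{lem:stairs}, some conjugate $h$ of $h_0$ has $z'\in\cD_i(h)$. Then $\cD_i(h)$ contains every leaf below $z$. It does not contain $z$, since $z$ and $z'$ have no common upper bound. Thus $g_0\prec h$ and $b_i(h)=z$. By Lemma~\ref{lem:forks}, the values of $b_i$ are dense in $L_i$. Using lower forks, so are those of $a_i$.

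For $i=0$, density and~\eqref{eq:cut} give a pair with $g\not\prec h$. For a skewed flow, all the sets $\cU(g)$ and $\cD(h)$ equal $\Lambda$. So $\Phi_1$ is branching, and density holds for $i=1$ too.

By density, \eqref{eq:cut} determines all order relations among these points:
\begin{align*}
a_i(g)<a_i(g')&\iff a_i(g)<b_i(h)\le a_i(g')\ \text{ for some }h,\\
b_i(h)<b_i(h')&\iff b_i(h)\le a_i(g)<b_i(h')\ \text{ for some }g,\\
b_i(h)<a_i(g)&\iff b_i(h)<b_i(h')\le a_i(g)\ \text{ for some }h'.
\end{align*}
So $a_0(g)\mapsto a_1(g)$, $b_0(h)\mapsto b_1(h)$ is an order isomorphism between dense subsets. It extends to an increasing homeomorphism $L_0\to L_1$.

Define the \emph{type} of $x\in\Lambda_i$ as the pair of sets $\{g:x\in\cU_i(g)\}$ and $\{h:x\in\cD_i(h)\}$. For $x\in L_i$, these are $\{g\prec h_0:a_i(g)<x\}$ and $\{h\succ g_0:x<b_i(h)\}$. Hence our homeomorphism preserves types, and distinct leaves of $L_i$ have distinct types.

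By Lemma~\ref{lem:stairs}, every leaf lies on the line of some pair $(g_0,h_0)$, and any leaf of the same type lies on the same line. So a leaf is determined by its type. The homeomorphisms of lines therefore fit together into the unique type-preserving bijection $\Lambda_0\to\Lambda_1$. It is equivariant because $G$ acts on types by conjugation.
\end{proof}

\subsection{Reconstruction of the orbit space}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
In each case of (F1), we construct an equivariant homeomorphism $\cO_0\to\cO_1$ which respects both foliations and the northward direction. By (F2), it comes from an orbit equivalence isotopic to the identity. This map preserves the orientation of $M$ and the direction of time, so it also preserves the eastward direction.

\medskip

\textit{Case 1: branching flows.} Proposition~\ref{prop:leaf} gives a conjugacy $\sigma^s$ between the spaces of horizontal leaves. The reversed flows, with $\alpha_s$ and $\alpha_u$ exchanged, have contact forms $(\alpha_-,-\alpha_+)$. So they also satisfy (4), and we get an orientation-preserving conjugacy $\sigma^u$ between the spaces of vertical leaves. The orbit space is the open subset of the product of the leaf spaces formed by the pairs that cross. It remains to show that $(\sigma^s,\sigma^u)$ preserves crossing.

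Let $\mathcal A$ be the common set of ascending elements and their inverses. For $h\in\mathcal A$, choose a side $H$ of a horizontal leaf with $h\overline H\subset H$. By Lemma~\ref{lem:axis}(2), any leaf $c$ misses $h^nH$ for large $n$. Let $\epsilon(c,h)\in\{+,-\}$ be the side of $c$ containing $h^nH$. It is also the side containing $h^nc$ for large $n$. So it is determined by the action on the oriented leaf space of $c$, and it is preserved by $\sigma^s$ and $\sigma^u$.

We claim that a horizontal leaf $x$ crosses a vertical leaf $v$ if and only if the pair $(\epsilon(x,h),\epsilon(v,h))$ takes all four values as $h$ ranges over $\mathcal A$. If $x$ and $v$ are disjoint, some side of $x$ misses some side of $v$, so one value is omitted.

Suppose that they cross at $p$. By Lemma~\ref{lem:quad}, each northern quadrant of $p$ contains a leaf $z>x$, and therefore contains $z^+$. By Lemma~\ref{lem:stairs}, there is an ascending $h$ with $z\le y<hy$ for some $y$. This $h$ realizes the signs of that quadrant. The southern quadrants are realized in the same way by inverses of ascending elements. This proves the claim, and with it Case~1.

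\medskip

\textit{Case 2: skewed flows.} By Proposition~\ref{prop:leaf} and symmetry, if one flow is skewed then both are. Let $\rho_i$ be the action on $\Lambda_i=\R$. In the model of (F1), we have $d(x,y)=\lfloor x-y\rfloor+1$ for $y<x$. So $\delta_i(g)$ is the translation number of $\rho_i(g)$, and $g$ is ascending exactly when it is positive. By Proposition~\ref{prop:same}, $\delta_0=\delta_1$ on all of $G$.

Following Ghys~\cite{Gh}, set
$$\sigma(x)=\sup_{g\in G}\rho_1(g)^{-1}\rho_0(g)(x).$$
This is finite, since $|\rho_i(g)(x)-x-\delta_i(g)|\le1$. The map $\sigma$ is non-decreasing, equivariant, and commutes with the unit translation. The open set where it is locally constant is $\rho_0$-invariant, and the closure of its image is $\rho_1$-invariant. Both actions are minimal, so $\sigma$ is a homeomorphism. Then $\sigma\times\sigma$ maps $\cO_0$ onto $\cO_1$.

\medskip

\textit{Case 3: suspensions.} Since (1) implies (4), we may replace each flow by an isotopically equivalent one which is smoothly conjugate to a linear suspension. Both have the same fiber subgroup $N\cong\Z^2$, the kernel of $G\to H_1(M;\R)$. On the cover $\widetilde M/N\cong T^2\times\R_t$, the contact forms of $\Phi_i$ can be written $e^ta_i\mp e^{-t}b_i$, where $(a_i,b_i)$ is a basis of $\mathrm{Hom}(N,\R)$. Their symplectizations are the open sets
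$$T^2\times C^i_\pm\subset T^*T^2,\qquad C^i_\pm=\R_{>0}\,a_i\mp\R_{>0}\,b_i.$$

We recover these cones as in Eliashberg's shape invariant~\cite{El91}. An isotopy from $\xi^0_\pm$ to $\xi^1_\pm$ gives a diffeomorphism $T^2\times C^0_\pm\to T^2\times C^1_\pm$ which preserves the Liouville form and induces the identity on $N$. For $c\in C^0_\pm$, the image of $T^2\times\{c\}$ becomes an exact Lagrangian after translation by $-c$. A closed exact Lagrangian in a cotangent bundle meets the zero section~\cite{Gr}, so $c\in C^1_\pm$. By symmetry $C^0_\pm=C^1_\pm$. Hence $a_1$ and $b_1$ are positive multiples of $a_0$ and $b_0$.

The orbit space $\cO_i$ is an affine plane over $N\otimes\R$, on which $N$ acts by translations. An element generating $G/N$ acts with a unique fixed point, and its linear part is given by conjugation on $N$. Taking this point as origin identifies $\cO_0$ with $\cO_1$ equivariantly. The cooriented foliations $\ker a_i$ and $\ker b_i$ correspond.
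\end{proof}

\section{Skewed flows and a single contact structure}

The separate estimates for $\slk_+$ and $\slk_-$ still carry information when only one of the two structures is known.

\begin{proof}[Proof of Theorem~\ref{thm:skew}]
By (F1), $\Phi_1$ is not a suspension. Let $u$ be loxodromic for both flows, and let $n$ be large. In the positively skewed plane $\cO_0$, a point is joined to its images under $u^n$ and $u^{-n}$ by staircases heading northeast or southwest. Such a staircase has $\min(n_S,n_E)=0$. So $\slk^0_+(u^{\pm n})=0$ by Propositions~\ref{prop:lower} and~\ref{prop:upper}, and Lemma~\ref{lem:compare} gives
$$2n\,\varphi_+(u)=\slk^1_+(u^n)-\slk^1_+(u^{-n}).$$

Suppose that $u$ is represented in $\cO_1$ by a rectilinear path with at most $C$ southward and at most $C$ eastward segments. By Proposition~\ref{prop:lower}, both $\slk_+^1(u^n)$ and $\slk^1_-(u^{-n})$ are at least $-2nC$. Therefore $2n\,\varphi_+(u)\ge-\slk^1(u^{-n})-4nC$. By Theorem~\ref{thm:formula},
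\begin{equation}\label{eq:phi}
\varphi_+(u)\ge\ell_1(u^{-1})-2C\ge\delta_1(u)-2C.
\end{equation}

Assume that $\Phi_1$ is not positively skewed, and take $p$ and $h\in P_p$ from Lemma~\ref{lem:exist} for $\Phi_1$. Let $g\in P_p$ be ascending for $\Phi_1$. If $\delta_0(g)\ne0$, set $f=1$. Otherwise, choose $f$ with $\delta_0(f)$ larger than the defect of $\delta_0$. For large $j$, the element $g^jf$ is loxodromic for both flows. It is represented by a northwest staircase followed by a translate of a fixed path, so~\eqref{eq:phi} holds with $C$ independent of $j$. Letting $j\to\infty$ gives $\varphi_+(g)\ge\delta_1(g)>0$.

This applies to $h$, and to $k^nh$ for all $k\in P_p$ and $n\ge1$. So $\varphi_+$ is non-zero and is non-negative on $P_p$, which contradicts Lemma~\ref{lem:stairs}(2).
\end{proof}

\appendix
\section{Density of forks}\label{app}

We use two theorems of Fenley. A transitive branching flow has both upper and lower forks~\cite{Fen95}. For any Anosov flow, a maximal set of leaves which are mutually non-separated from one side, with its natural order, is finite or ordered like $\Z$~\cite[Section 4]{Fen98}.

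\begin{proof}[Proof of Lemma~\ref{lem:forks}]
By symmetry, it suffices to treat upper forks. If $\Phi$ is transitive, every weak-stable leaf is dense in $M$, and the first theorem concludes.

Suppose that $\Phi$ is not transitive. The basins of the attractors are proper open subsets of $M$, saturated by weak-stable leaves. Their union is dense, and each weak-stable leaf in a basin is dense in that basin~\cite{BR,FH}. So it suffices to find an upper fork over each basin. Let $U\subset\Lambda$ be a connected component of the set of leaves over the basin of an attractor $\Omega$, and let $G_U$ be its stabilizer. Suppose that $U$ contains no upper fork.

If $x<y$ both lie in $U$, then $[x,y]\subset U$ by connectedness. If $y,y'>x$ are incomparable, the arcs $[x,y]$ and $[x,y']$ part at an upper fork and its partner. So for $x\in U$, the set $R_x=\{y\in U:y\ge x\}$ is totally ordered. The relation $R_x\cap R_{x'}\neq\emptyset$ is then an equivalence relation with open classes. Hence any two of the rays $R_x$ share a tail.

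By Lemma~\ref{lem:stairs}, some $y>x$ lies outside $U$. Let $e$ be the first point of $[x,y]$ not in $U$. Then $R_x=[x,e)$, because a leaf of $R_x$ incomparable with $e$ would give an upper fork in $U$. So the set $E$ of limit leaves at the upper end of the common tail is non-empty. It is $G_U$-invariant, and its leaves are mutually non-separated from below. By the second theorem, $G_U$ acts on $E$ through a cyclic group. The kernel of this action fixes a leaf, so it is cyclic as well. Consequently $G_U$ has an abelian subgroup of index at most two.

The attractor $\Omega$ contains unstable manifolds, and periodic orbits are dense in it. So we can find periodic points $p,p'\in\cO$ over $\Omega$ which lie in one small product rectangle, on distinct horizontal leaves $x,x'\in U$. They are fixed by non-trivial elements $k,k'\in G_U$, which commute after squaring. We may assume that $k'$ contracts the vertical leaf of $p'$. The leaves $k'^nx$, $n\ge0$, are then distinct, they all cross the rectangle, and they are all fixed by $k$. So $k$ fixes infinitely many points on the vertical leaf of $p$. This is impossible, since $p$ is its only fixed point on that leaf.
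\end{proof}

\end{document}
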